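\documentclass{amsart}

\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\arxiv}[1]{arXiv:\linebreak[0]\href{http://arxiv.org/abs/#1}{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ext}{{\textstyle\bigwedge}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{prob}{Problem}

\begin{document}

\title[The orthogonality graph in every dimension]{The Independence Number of the Orthogonality Graph in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the orthogonality graph on $\{-1,1\}^n$ has independence number $4\sum_{i<n/4}\binom{n-1}{i}$ for every $n$ divisible by $4$, as conjectured by Frankl and Newman.
We also find the least number of neighbours of a set of any given size in a parity class of this graph.
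In place of the usual rank argument, which needs $n/4$ to be a prime power, we use a form of algebraic shifting for the symplectic group in characteristic two.
\end{abstract}

\maketitle

\section{Introduction}

Two vectors of $\{-1,1\}^n$ are adjacent in the \textit{orthogonality graph} $\Omega_n$ when they differ in exactly $n/2$ places.
Upper bounds on its independence number $\alpha(\Omega_n)$ give lower bounds on the classical communication needed to simulate certain quantum protocols \cite{BCT,BCW,Galliard}.
By parity, only the case $4\mid n$ is of interest.
Here a construction of Frankl \cite{Frankl} and Galliard \cite{Galliard} shows that $\alpha(\Omega_n)$ is at least
\[
	a_n:=4\sum_{i=0}^{n/4-1}\binom{n-1}{i}=(1.7547\ldots+o(1))^n,
\]
and Frankl (see \cite[p.~275]{FR}) and Newman \cite{Newman} conjectured that equality always holds.
This was proved by Frankl \cite{Frankl} when $n/4$ is a power of an odd prime, by de Klerk and Pasechnik \cite{KP} for $n=16$, and by Ihringer and Tanaka \cite{IT} when $n$ is a power of two.
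The last paper also reports a referee's verification for $n=24$ and poses the next case, $n=40$, as a problem.
For arbitrary $n$, Frankl and R\"odl \cite{FR} obtained the bound $1.99^n$.
Kupavskii, Sagdeev and Zakharov \cite{KSZ} gave an efficient way to reduce such problems to the prime case, but it loses a constant factor in the exponent of the density; see \cite{AKKR} for a recent account.
We prove the conjecture in full.

\begin{thm}\label{main}
For every positive integer $n$ divisible by $4$, we have $\alpha(\Omega_n)=a_n$.
\end{thm}

In particular, $\alpha(\Omega_{40})=1171001472$.
As $\Omega_n$ is vertex-transitive, its fractional chromatic number is $2^n/a_n$, and by \cite{Lovasz} its chromatic number exceeds this by a factor of at most $1+\ln a_n$.

From now on we work in $\F_2^n$, identify vectors with subsets of $[n]=\{1,\dots,n\}$, and use Hamming distance.
Theorem~\ref{main} comes from a statement about two codes, which replaces a single forbidden distance by a bound on all distances.

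\begin{thm}\label{transfer}
Let $2\leqslant d\leqslant n\leqslant 2d-1$.
Let $A,B\subseteq\F_2^n$ be nonempty, and suppose that every distance between a word of $A$ and a word of $B$ has the parity of $d$ but differs from $d$.
Then there are families $A^*,B^*$ of subsets of $[n]$ with $|A^*|\geqslant|A|$, $|B^*|\geqslant|B|$ and
\[
	|X\cup Y|\leqslant d-2\qquad\text{for all } X\in A^*,\ Y\in B^*.
\]
If $A=B$, then we may take $A^*=B^*$.
\end{thm}

We record two further consequences.
The first removes the prime power hypothesis from the bound that the method of Frankl and Wilson \cite{FW} gives for codes.

\begin{cor}\label{codes}
Let $d$ be even and $d\leqslant n<2d$.
A binary code of length $n$ without two words at distance $d$ has at most $2\sum_{i<d/2}\binom{n}{i}$ words.
\end{cor}

This is sharp for $n=2d-1$.
It is always within a factor $2$ of the truth, as the words with fewer than $d/2$ ones in the first $n-1$ places show.
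Jiang and Yang \cite{JY} recently found the exact maximum when $n-d$ is at most about $\sqrt n$.

The second is an exact isoperimetric inequality.
For even $n$, let $h(a)$ be the least possible number of points of $\F_2^{n-1}$ within distance $n/2$ of a set of size $a$.
Harper's theorem \cite{Harper} gives $h$ explicitly: the minimum is attained by an initial segment of the simplicial order, and so by a ball when $a$ is the size of a ball.

\begin{cor}\label{iso}
Let $n\geqslant4$ be even and $1\leqslant k\leqslant 2^{n-1}$.
Over all sets $A$ of $k$ even-weight vertices of $\Omega_n$, the minimum number of vertices adjacent to some member of $A$ is $2h(\lceil k/2\rceil)-2^{n-1}$.
\end{cor}

Our proof is in characteristic two for every $n$.
We turn a code into a subspace of an exterior algebra, where the forbidden distance gives one bilinear condition for each matching of the coordinates.
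Taken together, these conditions are invariant under a symplectic group, which allows us to shift.
Several ingredients have predecessors.
Enomoto, Frankl, Ito and Nomura \cite{EFIN} paired up coordinates to show that a \emph{linear} code of length $4t$ without weight $2t$ has dimension at most $2t$.
Filtrations of group algebras were used to study sumsets by Petrov \cite{Petrov}; see also Dvir and Moran \cite{DM} for a related polynomial argument.
Lemma~\ref{invariant} is an instance of the connection between symmetric and symplectic groups in characteristic two studied by Gow and Kleshchev \cite{GK}.
Algebraic shifting is due to Kalai \cite{Kalai}.
Scott and Wilmer \cite{SW} studied mutually annihilating subspaces of exterior algebras through their leading monomials, and Woodroofe \cite{Woodroofe} applied Borel's fixed point theorem, for the general linear group, to the Erd\H{o}s--Ko--Rado problem.

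\section{Proof of the Theorems}

We first prove Theorem~\ref{transfer}.
Put $m=d-1$ and $s=n-d$, so that $0\leqslant s\leqslant m$ and $n=m+s+1$.
For Theorem~\ref{main} only the case $s=m$ is needed.

\subsection{From codes to the exterior algebra}

Append zeros so that $A$ and $B$ lie in $\F_2^{2m+1}$, whose standard basis we denote by $\eps_1,\dots,\eps_{2m+1}$.
Let $W$ be the subspace of even-weight vectors, and let $W_0\subseteq W$ consist of those supported on $[n]$.
Then $\dim W=2m$ and $\dim W_0=m+s$.
Choose $x_0\in A$ and $y_0\in B$, with $x_0=y_0$ if $A=B$, and replace $A$ and $B$ by $A+x_0$ and $B+y_0$.
By the parity hypothesis, now $A,B\subseteq W_0$.
The vector $z_0=x_0+y_0$ has weight congruent to $m+1$ modulo $2$, and no vector of $A+B+z_0$ has weight $m+1$.

By a \textit{matching} we mean a set $M$ of $m$ disjoint pairs in $[2m+1]$.
Let $L_M\subseteq W$ be the span of the $m$ vectors $\eps_i+\eps_j$ with $\{i,j\}\in M$, and let $\lambda_M\in\Ext^mW$ be their exterior product.
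Consider the vectors that have exactly one $1$ on each pair of $M$ and a $1$ in the remaining place.
They form a coset of $L_M$, and they all have weight $m+1$.
Translating this coset by $z_0$, we see that
\begin{equation}\label{miss}
	\text{for every matching $M$, some coset of $L_M$ in $W$ is disjoint from $A+B$.}
\end{equation}

Let $\F_2[W]$ be the group algebra, with basis $\delta_w$ $(w\in W)$ and product $\delta_w\delta_{w'}=\delta_{w+w'}$, and let $J$ be its augmentation ideal.
If $w_1,\dots,w_N$ is a basis of $W$ and $\xi_i=1+\delta_{w_i}$, then
\[
	\F_2[W]=\F_2[\xi_1,\dots,\xi_N]/(\xi_1^2,\dots,\xi_N^2),\qquad J=(\xi_1,\dots,\xi_N).
\]
The map $w\mapsto 1+\delta_w$ is linear modulo $J^2$, so it identifies $\Ext W$ with the graded algebra $\bigoplus_kJ^k/J^{k+1}$.
Moreover, $J^N$ is spanned by $\xi_1\cdots\xi_N=\sum_{w\in W}\delta_w$.
All this holds for any finite vector space over $\F_2$, and the identification commutes with linear maps.
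In characteristic two the exterior algebra is commutative, and the \textit{contraction} with a linear functional $\mu$ is the derivation that sends each vector $w$ to the scalar $\mu(w)$.

Let $\F_2A$ be the span of the $\delta_x$ with $x\in A$.
Let $U_k\subseteq\Ext^kW$ be the image of $\F_2A\cap J^k$ in $J^k/J^{k+1}$, and put $U=\bigoplus_kU_k$.
Define $U'=\bigoplus_kU'_k$ from $B$ in the same way.
Then
\[
	\dim U=|A|,\qquad \dim U'=|B|.
\]
By extending a basis of $W_0$ to a basis of $W$, we also see that $U,U'\subseteq\Ext W_0$.

\begin{lem}\label{exterior}
The spaces $U$ and $U'$ are closed under all contractions, and $U_k\wedge U'_{m-k}\wedge\lambda_M=0$ for all $0\leqslant k\leqslant m$ and all matchings $M$.
\end{lem}

\begin{proof}
For a linear functional $\mu$ on $W$, the map $\delta_w\mapsto\mu(w)\delta_w$ is a derivation of $\F_2[W]$, so it sends $J^k$ into $J^{k-1}$.
It sends $1+\delta_w$ to $\mu(w)$ modulo $J$, so on $\Ext W$ it induces the contraction with $\mu$.
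Since it preserves $\F_2A$ and $\F_2B$, the first claim follows.

Let $u\in U_k$ and $u'\in U'_{m-k}$ be represented by $p\in\F_2A\cap J^k$ and $p'\in\F_2B\cap J^{m-k}$.
The image of $pp'$ in $\F_2[W/L_M]$ lies in the $m$th power of the augmentation ideal.
As $\dim W/L_M=m$, this image is either zero or the sum of all group elements.
But $pp'$ is supported on $A+B$, so \eqref{miss} excludes the second possibility.
Hence $u\wedge u'$ maps to zero in $\Ext^m(W/L_M)$, which means that $u\wedge u'\wedge\lambda_M=0$.
\end{proof}

\subsection{Symplectic symmetry}

Let $K$ be the algebraic closure of $\F_2$.
Put $V=K\otimes W$ and $V_0=K\otimes W_0$, and extend scalars in $U$ and $U'$ as well.
By linearity, Lemma~\ref{exterior} remains true over $K$.
The form $\beta(x,y)=\sum_ix_iy_i$ is alternating on $V=\{x\in K^{2m+1}:\sum_ix_i=0\}$, and it is nondegenerate because the all-one vector is not in $V$.
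Let $\Sigma\subseteq\Ext^mV$ be the $K$-span of the $\lambda_M$.
It is clearly invariant under permutations of the coordinates, but much more is true.

\begin{lem}\label{invariant}
The space $\Sigma$ is invariant under the symplectic group $\Sp(V)$.
\end{lem}

\begin{proof}
For $v\in V$, let $D_v$ be the operator on $\Ext V$ that contracts with $\beta(v,\cdot)$ and then multiplies by $v$.
Since $v\wedge v=0$, the transvection $x\mapsto x+c\beta(v,x)v$, where $c\in K$, acts on $\Ext V$ as $1+cD_v$.
For $v=\eps_i+\eps_j$ and $c=1$, this transvection interchanges the coordinates $i$ and $j$.
Hence $D_{\eps_i+\eps_j}$ preserves $\Sigma$.

The vectors $v_i=\eps_i+\eps_{2m+1}$ $(1\leqslant i\leqslant2m)$ form a basis of $V$, and $v_i+v_j=\eps_i+\eps_j$.
As $D_v$ depends quadratically on $v$, for $v=\sum_ic_iv_i$ we have
\[
	D_v=\sum_ic_i^2D_{v_i}+\sum_{i<j}c_ic_j\bigl(D_{v_i+v_j}+D_{v_i}+D_{v_j}\bigr).
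\]
So every $D_v$ preserves $\Sigma$, and therefore so does every symplectic transvection.
These generate $\Sp(V)$ \cite[Chapter~8]{Taylor}.
\end{proof}

\subsection{Shifting}

The vectors $f_i=\eps_{2i-1}+\eps_{2i}$ $(1\leqslant i\leqslant m)$ span a maximal totally isotropic subspace.
Complete them to a symplectic basis by vectors $e_1,\dots,e_m$, so that $\beta(e_i,f_i)=1$ and all other pairs of basis vectors are orthogonal.
For $S,T\subseteq[m]$, write $e_Sf_T$ for the product of the $e_i$ $(i\in S)$ and the $f_i$ $(i\in T)$ in $\Ext V$.
Note that $f_{[m]}\in\Sigma$.
Let $\partial_{e_i}$ and $\partial_{f_i}$ be the contractions with the coordinate functionals of this basis.
The elements of $\Sp(V)$ that are upper triangular in the ordered basis
\begin{equation}\label{order}
	e_1,\dots,e_m,f_m,\dots,f_1
\end{equation}
form a Borel subgroup $G$; in particular, $G$ is connected and solvable.

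Regard $(U,U',V_0)$ as a point in a product of Grassmannians, with one factor for each $U_k$, one for each $U'_k$, and one for $V_0$.
It satisfies the following conditions:
\begin{enumerate}
\item[(i)] $U,U'\subseteq\Ext V_0$;
\item[(ii)] $U$ and $U'$ are closed under all contractions;
\item[(iii)] $U_k\wedge U'_{m-k}\wedge\Sigma=0$ for $0\leqslant k\leqslant m$;
\item[(iv)] $U=U'$, in the case that $A=B$.
\end{enumerate}
These conditions are Zariski closed, and by Lemma~\ref{invariant} they are preserved by $\Sp(V)$.
Borel's theorem \cite[Theorem~10.4]{Borel} states that a connected solvable linear algebraic group acting on a nonempty projective variety over an algebraically closed field has a fixed point.
We may therefore replace $(U,U',V_0)$ by a triple of the same dimensions that satisfies (i)--(iv) and is \emph{fixed by $G$}.

The group $G$ contains the torus of maps $e_i\mapsto c_ie_i$, $f_i\mapsto c_i^{-1}f_i$.
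It also contains $1+cE$ for all $c\in K$, where $E$ is the restriction to $V$ of any of the derivations
\begin{equation}\label{roots}
	e_i\partial_{e_j}+f_j\partial_{f_i}\quad(i<j),\qquad
	e_i\partial_{f_i},\qquad
	e_j\partial_{f_i}+e_i\partial_{f_j}\quad(i<j).
\end{equation}
The action of $1+cE$ on $\Ext V$ is a polynomial in $c$ whose linear coefficient is the derivation itself.
As $K$ is infinite, $U$, $U'$ and $V_0$ are invariant under all the operators \eqref{roots}.
The torus shows that $V_0$ is spanned by some of the vectors \eqref{order}, and the first two types of operator show that these form an initial segment.
Thus
\begin{equation}\label{V0}
	V_0=\langle e_1,\dots,e_m,f_m,\dots,f_{m-s+1}\rangle.
\end{equation}
Define
\[
	\cS=\{S\subseteq[m]:e_S\in U\},\qquad \cS'=\{S\subseteq[m]:e_S\in U'\}.
\]

\begin{lem}\label{trace}
Each of $\cS$ and $\cS'$ is closed under taking subsets and under replacing an element of a set by a smaller one outside that set.
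Moreover, $S\cup S'\ne[m]$ for all $S\in\cS$ and $S'\in\cS'$, and neither family contains $[m]$.
\end{lem}

\begin{proof}
The first claim follows by applying $\partial_{e_j}$ and the first operator in \eqref{roots}.
If $S\cup S'=[m]$, then $[m]\setminus S\in\cS'$, and $e_S\wedge e_{[m]\setminus S}\wedge f_{[m]}\ne0$ contradicts (iii).
Finally, $U$ and $U'$ are nonzero and graded, so by (ii) they contain $1$.
Thus both families contain the empty set, and so neither contains $[m]$.
\end{proof}

Give $e_i$ the \textit{height} $2^{2i}$ and $f_i$ the height $2^{2i-1}$, and let the height of a monomial be the sum of the heights of its factors.
Distinct monomials have distinct heights.
Let $\cP$ be the set of pairs $(S,T)$ such that $e_Sf_T$ is the highest monomial of some nonzero element of $U$.
By Gaussian elimination, $|\cP|=\dim U=|A|$.

\begin{lem}\label{moves}
Let $(S,T)\in\cP$.
\begin{enumerate}
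\item[(a)] $T\cap[m-s]=\emptyset$.
\item[(b)] If $i\in T$, then $(S,T\setminus\{i\})\in\cP$, and $(S\cup\{j\},T\setminus\{i\})\in\cP$ for every $j\in[m]\setminus S$ with $j\geqslant i$.
\item[(c)] If $T=\emptyset$, then $S\in\cS$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from (i) and \eqref{V0}.
Let $u\in U$ have highest monomial $e_Sf_T$.
Each of the operators $\partial_{f_i}$ and $e_j\partial_{f_i}$ changes by a constant the height of every monomial that it does not annihilate.
Applying $\partial_{f_i}$ and $e_i\partial_{f_i}$ to $u$ therefore gives the first claim of (b) and the case $j=i$ of the second.
For $j>i$, apply $e_j\partial_{f_i}+e_i\partial_{f_j}$.
The first summand raises heights and the second lowers them, so the highest monomial of the result is $e_{S\cup\{j\}}f_{T\setminus\{i\}}$.

For (c), note that no other monomial of degree $|S|$ has the same torus character $\prod_{i\in S}c_i$ as $e_S$.
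Since $U$ is graded and torus-invariant, and $e_S$ occurs in $u$, we get $e_S\in U$.
\end{proof}

\subsection{Counting}

For $R\subsetneq[m]$, let $\ell(R)$ be the length of its final run, so that $m-\ell(R)$ is the largest element of $[m]\setminus R$.

\begin{lem}\label{count}
We have $\displaystyle|A|\leqslant\sum_{R\in\cS}\binom{s+1+\ell(R)}{\ell(R)}$, and likewise for $B$ and $\cS'$.
\end{lem}

\begin{proof}
Given $(S,T)\in\cP$, let $Q$ consist of the $k$ largest elements of $[m]\setminus S$, where $k$ is as large as possible subject to
\[
	g(i):=|T\cap[i]|-|Q\cap[i]|\geqslant0\qquad\text{for all } 0\leqslant i\leqslant m.
\]
This condition says that, for each $j\leqslant k$, the $j$th smallest element of $T$ exists and is at most the $j$th smallest element of $Q$.
By Lemma~\ref{moves}, we can exchange these $k$ elements of $T$ for the elements of $Q$ and delete the rest of $T$.
Hence $R:=S\cup Q$ belongs to $\cS$.

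Fix $R\in\cS$ and put $\ell=\ell(R)$.
It suffices to show that at most $\binom{s+1+\ell}{\ell}$ pairs $(S,T)$ lead to $R$.
Such a pair is determined by $(Q,T)$, and $Q\cap[m-\ell]=\emptyset$.
Moreover,
\begin{equation}\label{minimum}
	\min_{m-\ell\leqslant i\leqslant m}g(i)=0,
\end{equation}
for otherwise we could have added $m-\ell$ to $Q$.

As $i$ increases, $g$ performs a walk with four kinds of step, according to whether $i\in T$ and whether $i\in Q$; the increments are $+1,0,0,-1$.
Among the $4^r$ such walks with $r$ steps starting at $0$, exactly $\binom{2r}{r-j}$ end at $-j$.
By the reflection principle, for $j\geqslant0$ the number that visit $-j$ equals the number that end at or below $-j$ plus the number that end strictly below $-j$.
So the number with minimum exactly $-j$ is
\[
	\binom{2r}{r-j}+\binom{2r}{r-j-1}=\binom{2r+1}{r-j}.
\]
Suppose that $\ell\leqslant s$.
By Lemma~\ref{moves}(a), there are at most $\binom{s-\ell}{j}$ choices of $T\cap[m-\ell]$ with $g(m-\ell)=j$.
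By \eqref{minimum}, the remaining $\ell$ steps form a walk with minimum $-j$.
The number of pairs is thus at most
\[
	\sum_{j\geqslant0}\binom{s-\ell}{j}\binom{2\ell+1}{\ell-j}=\binom{s+1+\ell}{\ell}.
\]
If $\ell>s$, then Lemma~\ref{moves}(a) and $g\geqslant0$ show that both $T$ and $Q$ miss $[m-s]$.
The last $s$ steps then form a walk with minimum $0$, which leaves at most $\binom{2s+1}{s+1}\leqslant\binom{s+1+\ell}{s+1}=\binom{s+1+\ell}{\ell}$ pairs.
The same argument applies to $U'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
For $R\in\cS$ and $\ell=\ell(R)$, let
\[
	A_R=\bigl\{X\subseteq[n]:|X|=|R|,\ X\cap[m-\ell]=R\cap[m-\ell]\bigr\}.
\]
Then $|A_R|=\binom{n-m+\ell}{\ell}=\binom{s+1+\ell}{\ell}$.
If $X\in A_R$ and $k=|X\setminus[m]|$, then $R$ consists of $X\cap[m]$ and the $k$ largest elements of $[m]\setminus X$.
In particular, $X$ determines $R$, so the families $A_R$ are disjoint.
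By Lemma~\ref{count}, their union $A^*$ has at least $|A|$ members.
Define $B^*$ from $\cS'$ in the same way; by (iv), $A^*=B^*$ if $A=B$.

Let $X\in A^*$ and $Y\in B^*$, and put $k=|X\setminus[m]|$ and $k'=|Y\setminus[m]|$.
By the description of $R$ above and Lemma~\ref{trace}, adding \emph{any} $k$ or fewer elements of $[m]$ to $X\cap[m]$ gives a member of $\cS$.
Similarly, adding any $k'$ or fewer to $Y\cap[m]$ gives a member of $\cS'$.
If $|X\cup Y|\geqslant m$, then $X\cup Y$ misses at most $k+k'$ elements of $[m]$.
Sharing these out, we obtain $S\in\cS$ and $S'\in\cS'$ with $S\cup S'=[m]$, contrary to Lemma~\ref{trace}.
Hence $|X\cup Y|\leqslant m-1=d-2$.
\end{proof}

\subsection{The consequences}

We use Katona's theorem \cite{Katona}: if $2r<n$ and every two members of a family of subsets of $[n]$ have a union of size at most $2r$, then the family has at most $\sum_{i\leqslant r}\binom{n}{i}$ members.

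\begin{proof}[Proof of Corollary~\ref{codes}]
Split the code into its even-weight and odd-weight words.
Apply Theorem~\ref{transfer} to each nonempty part, with $A=B$, and then Katona's theorem with $r=d/2-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Split an independent set of $\Omega_n$ according to the last coordinate, and delete that coordinate.
This gives two codes of length $n-1$ without distance $n/2$.
By Corollary~\ref{codes}, each has at most $a_n/2$ words.
The lower bound is the construction of \cite{Frankl,Galliard}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{iso}]
Put $d=n/2$ and $a=\lceil k/2\rceil$.
The neighbours of $A$ lie among the $2^{n-1}$ vertices whose weight has the parity of $d$.
Let $B$ be the set of non-neighbours among these vertices.
We must show that the largest possible value of $|B|$ is $2(2^{n-1}-h(a))$.

For the upper bound, we may assume that $B\ne\emptyset$.
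At least $a$ words of $A$ share their last coordinate.
As $B$ is closed under complementation, exactly half of its words have this last coordinate too.
Delete it, and apply Theorem~\ref{transfer} in length $2d-1$ to get $A^*$ and $B^*$.
The complement of any member of $B^*$ is at distance at least $d+1$ from all members of $A^*$.
Hence $|B|/2\leqslant|B^*|\leqslant2^{n-1}-h(a)$.

For the construction, we may assume that $h(a)<2^{n-1}$.
Let $A_1\subseteq\F_2^{n-1}$ be a set of size $a$ attaining $h(a)$.
Let $B_1$ consist of the complements of the $2^{n-1}-h(a)$ points at distance more than $d$ from $A_1$.
All distances between $A_1$ and $B_1$ are at most $d-2$.
Append a coordinate so that the words of $A_1$ have even weight and those of $B_1$ have weight of the parity of $d$.
By parity, these distances are still at most $d-2$.
Now close both sets under complementation.
This doubles their sizes, since two complementary words cannot both be within distance $d-2$ of a third, and it creates only distances of at least $d+2$ between the two sets.
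Any $k$ words of the first set form the required $A$.
\end{proof}

\section{Future Work}

Our argument needs $n<2d$, because it works with a matching of $2d-1$ coordinates.
It would be interesting to know whether a variant removes the prime power hypothesis from the uniform Frankl--Wilson theorem \cite{FW}, where the ground set may be arbitrarily large.
Also, the passage to a fixed point of $G$ preserves the size of a code but forgets its shape, so we leave the cases of equality open.

\begin{prob}
Determine all independent sets of size $a_n$ in $\Omega_n$.
\end{prob}

\begin{thebibliography}{99}

\bibitem{AKKR}
A. Akhiiarov, M. Koshelev, A. Kupavskii, and A. Raigorodskii, A polynomial method over formal power series, \arxiv{2610.39460}.

\bibitem{Borel}
A. Borel, \textit{Linear Algebraic Groups}, 2nd ed., Springer, New York, 1991.

\bibitem{BCT}
G. Brassard, R. Cleve, and A. Tapp, Cost of exactly simulating quantum entanglement with classical communication, Phys. Rev. Lett. 83 (1999), 1874--1877.

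\bibitem{BCW}
H. Buhrman, R. Cleve, and A. Wigderson, Quantum vs. classical communication and computation, in: Proc. 30th ACM Symposium on Theory of Computing, 1998, pp.~63--68.

\bibitem{DM}
Z. Dvir and S. Moran, A Sauer--Shelah--Perles lemma for sumsets, \arxiv{1806.05737}.

\bibitem{EFIN}
H. Enomoto, P. Frankl, N. Ito, and K. Nomura, Codes with given distances, Graphs Combin. 3 (1987), 25--38.

\bibitem{Frankl}
P. Frankl, Orthogonal vectors in the $n$-dimensional cube and codes with missing distances, Combinatorica 6 (1986), 279--285.

\bibitem{FR}
P. Frankl and V. R\"odl, Forbidden intersections, Trans. Amer. Math. Soc. 300 (1987), 259--286.

\bibitem{FW}
P. Frankl and R. M. Wilson, Intersection theorems with geometric consequences, Combinatorica 1 (1981), 357--368.

\bibitem{Galliard}
V. Galliard, Classical pseudo-telepathy and colouring graphs, diploma thesis, ETH Z\"urich, 2001.

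\bibitem{GK}
R. Gow and A. Kleshchev, Connections between the representations of the symmetric group and the symplectic group in characteristic 2, J. Algebra 221 (1999), 60--89.

\bibitem{Harper}
L. H. Harper, Optimal numberings and isoperimetric problems on graphs, J. Combin. Theory 1 (1966), 385--393.

\bibitem{IT}
F. Ihringer and H. Tanaka, The independence number of the orthogonality graph in dimension $2^k$, Combinatorica 39 (2019), 1425--1428.

\bibitem{JY}
J. Jiang and C. Yang, Binary codes with a forbidden distance, \arxiv{2611.04523}.

\bibitem{Kalai}
G. Kalai, Algebraic shifting, in: Computational Commutative Algebra and Combinatorics (Osaka, 1999), Adv. Stud. Pure Math. 33, 2002, pp.~121--163.

\bibitem{Katona}
G. O. H. Katona, Intersection theorems for systems of finite sets, Acta Math. Acad. Sci. Hungar. 15 (1964), 329--337.

\bibitem{KP}
E. de Klerk and D. V. Pasechnik, A note on the stability number of an orthogonality graph, European J. Combin. 28 (2007), 1971--1979.

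\bibitem{KSZ}
A. Kupavskii, A. Sagdeev, and D. Zakharov, Cutting corners, \arxiv{2211.17150}.

\bibitem{Lovasz}
L. Lov\'asz, On the ratio of optimal integral and fractional covers, Discrete Math. 13 (1975), 383--390.

\bibitem{Newman}
M. W. Newman, Independent sets and eigenspaces, Ph.D. thesis, University of Waterloo, 2004.

\bibitem{Petrov}
F. Petrov, Combinatorial results implied by many zero divisors in a group ring, \arxiv{1606.03256}.

\bibitem{SW}
A. Scott and E. Wilmer, Combinatorics in the exterior algebra and the Bollob\'as Two Families Theorem, \arxiv{1907.06019}.

\bibitem{Taylor}
D. E. Taylor, \textit{The Geometry of the Classical Groups}, Heldermann, Berlin, 1992.

\bibitem{Woodroofe}
R. Woodroofe, An algebraic groups perspective on Erd\H{o}s--Ko--Rado, Linear Multilinear Algebra 70 (2022); \arxiv{2007.03707}.

\end{thebibliography}

\end{document}
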